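\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}\newcommand{\CN}{\mathcal N}
\newcommand{\CG}{\mathcal G}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}\newcommand{\fP}{\mathfrak P}
\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Norm}{\mathrm{Norm}}\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\len}{length}
\font\cyr=wncyr10 \newcommand{\Sha}{\hbox{\cyr X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Elliptic units and points of arbitrary rank]{Elliptic units and rational points on cube sum curves of arbitrary rank}
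\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
CM points solve the equation $x^3+y^3=p$ for primes $p\equiv4,7,8\bmod 9$. They give nothing for $p\equiv1\bmod9$, where the rank should be $0$ or $2$. We show that the rational points of a CM elliptic curve of any rank can be recovered from elliptic units of polynomially bounded conductor. As a result, for every prime $p$, all solutions of $x^3+y^3=p$ with at most $h$ digits can be found in deterministic time polynomial in $p$ and $h$. The proof is unconditional.
\end{abstract}
\maketitle

\section{Introduction}

Sylvester's problem asks for the rational solutions of $x^3+y^3=p$, where $p>3$ is a prime. This curve is isogenous to $E_p:y^2=x^3+\frac{p^2}{4}$. By the classical descent, the rank is $0$ for $p\equiv2,5\bmod9$, at most $1$ for $p\equiv4,7,8\bmod9$, and at most $2$ for $p\equiv1\bmod9$. In 1994, Elkies announced a construction of solutions in the $4,7$ cases \cite{Elk94}. In 2026, Yin constructed non-torsion CM points in these cases \cite{Yin1} and proved an explicit Gross--Zagier formula for them \cite{Yin2}. Burungale and Tian then settled the $8$ case \cite{BT}, and the full BSD formula in Selmer corank at most one has been announced in \cite{OA}. Yin's formula shows that the number of digits of his solution is of the order $p^{1/3}L'(E_p,1)$. So a power of $p$ is the natural scale for the cost of writing down a solution.

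The class $p\equiv1\bmod9$ remains. Here the root number is $+1$, so a solution forces $L(E_p,s)$ to vanish to order at least two, and the Gross--Zagier formula makes the Heegner points torsion. One would like a construction from complex multiplication which still produces the solutions, at a cost polynomial in $p$ and in their length. In this paper we give one.

\begin{theorem}\label{cube}
There are an absolute constant $c$ and a deterministic algorithm which, given a prime $p$ and an integer $h\geq1$, finds all coprime integers $X,Y,Z$ with
\[X^3+Y^3=pZ^3,\qquad |X|,|Y|,|Z|\leq2^h\]
in at most $(ph)^c$ bit operations. The same holds for every positive integer $n$ in place of $p$, with $c$ depending only on the number of prime factors of $n$.
\end{theorem}

This is a special case of a result on CM curves. Let $K$ be an imaginary quadratic field of class number one and $\ell$ the prime ramified in $K$. Let
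\[E:y^2=x^3+Ax+B,\qquad A,B\in\CO_K,\qquad H=\max(2,|A|,|B|),\]
be an elliptic curve with CM by $\CO_K$. Let $S$ consist of the primes of $K$ dividing $6\ell$ and the primes of bad reduction, and put
\[s(E)=\#S+\dim_{\BF_\ell}\mathrm{Cl}\big(K(E[\ell])\big)\otimes\BF_\ell .\]
We say that $P\in E(K)$ has \emph{height at most $h$} if $P=O$, or if $x(P)=u/w$ with $u,w\in\CO_K$ and $|u|,|w|\leq2^h$.

\begin{theorem}\label{main}
For every $s$ there are a constant $c$ and a deterministic algorithm which, given $E$ with $s(E)\leq s$ and an integer $h\geq1$, finds all points of $E(K)$ of height at most $h$ in at most $(Hh)^c$ bit operations.
\end{theorem}

Up to an isogeny of degree at most $3$, this covers all CM elliptic curves over $\BQ$. It also covers the curves $E_\varpi$ over $\BQ(\sqrt{-3})$ used in \cite{Yin2}. For the congruent number curves $y^2=x^3-n^2x$ we have $K(E[2])=K$, so again $c$ depends only on the number of prime factors of $n$. We assume neither a Riemann hypothesis nor the finiteness of $\Sha$.

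\begin{coro}\label{bsd}
Suppose that $A,B\in\BZ$ and $s(E)\leq s$. Given an upper bound $R\geq1$ for the regulator of $E(\BQ)$, one can compute generators of $E(\BQ)$ in deterministic time $(HR)^{c}$, with $c$ depending only on $s$. If the BSD conjecture holds for $E$, the time is polynomial in $H$. In particular, under the BSD conjecture for $E_p$, one can decide whether $p$ is a sum of two rational cubes, and exhibit the cubes, in time polynomial in $p$.
\end{coro}

The arithmetic input is the following theorem, which takes the place of the CM point.

\begin{theorem}\label{radical}
For every $s$ there are integers $\nu,c$ with the following property. Let $s(E)\leq s$ and let $N>1$ be a power of $\ell$. Then $N$ has a multiple $M\leq(HN)^c$, with at most $c$ prime factors, such that for all $P\in E(K)$ the solutions of $NQ=\ell^\nu P$ are defined over the field obtained from $K(E[M])$ by adjoining the $N$-th roots of its units.
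\end{theorem}

The units can be computed from elliptic units. So we obtain the field of definition of $Q$ without knowing $P$ and without computing a class group. Once $N^2$ exceeds the height of $\ell^\nu P$, lattice reduction recovers $Q$ from this field.

Let us compare this with earlier work. In rank one, points can be computed from Heegner points \cite{Elk94}, from the canonical height \cite{Sil99}, or from Rubin's $p$-adic formula \cite{Rub92}. In higher rank, the published methods known to us are a direct search, as in Manin's conditional algorithm \cite{Man}, and a search on $n$-coverings for a fixed $n$, see \cite{CFOSS,Fis,FS}. Their running times are exponential in $h$. Kolyvagin classes on curves of rank two were computed in \cite{JLS}, without passing to points.

Our lattice step combines two known ideas. One is the $p$-adic auxiliary function of Coppersmith, Elkies and Heath-Brown \cite{Cop,Elk00,HB}. The other is the observation of Ellenberg and Venkatesh \cite{EV} that such methods improve on \'etale covers of large degree. Theorem \ref{radical} is a capitulation statement. Capitulation in abelian extensions was proved by Kurihara \cite{Kur} and Bosca \cite{Bos}, and the point here is the polynomial bound for $M$. To get it, we apply Kolyvagin's derivative \cite{Kol,Rub91} to units given by minors, in the manner of Burns and Sano \cite{BS}. We choose the auxiliary primes by conditions which are abelian over a field of bounded degree, so that a theorem of Linnik type applies.

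We do not prove that $L(E_p,1)=0$ implies the existence of a solution. Our construction finds the solutions which exist. We have also made no attempt to obtain small exponents.

The paper is arranged as follows. Section \ref{U} constructs the units and their radical extensions. Section \ref{P} proves Theorems \ref{cube}, \ref{main} and Corollary \ref{bsd}, granting a cohomological form of Theorem \ref{radical}. That statement is proved in Section \ref{C}.

\section{Elliptic units}\label{U}

We fix $s$ and assume $s(E)\leq s$. The word \emph{bounded} and the symbol $O(\cdot)$ refer to constants depending only on $s$. Let $\Delta$ be the discriminant of the equation of $E$. Let $\CO=\CO_K\otimes\BZ_\ell$, with uniformizer $\lambda$, and put
\[\CO_j=\CO/\ell^j\CO,\qquad W_j=E[\ell^j],\qquad K_j=K(W_j).\]
Then $W_j$ is free of rank one over $\CO_j$ and has length $2j$. The group $G_K$ acts on it through a character $\psi:G_K\to\CO^\times$. We write $N=\ell^m$ and $W=W_m$. For a finite set of primes $\Sigma\supset S$, we write $H^i_\Sigma(\cdot)=H^i(G_{K,\Sigma},\cdot)$. Since $K$ is imaginary quadratic, $G_{K,\Sigma}$ has $\ell$-cohomological dimension at most $2$, and Tate's Euler characteristic formula reads
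\begin{equation}\label{euler}
\len H^1_\Sigma(X)=\len H^0_\Sigma(X)+\len H^2_\Sigma(X)+\len X
\end{equation}
for a finite $\CO[G_{K,\Sigma}]$-module $X$. For this and for Poitou--Tate duality, see \cite[Chapter VIII]{NSW}.

\begin{lemma}\label{bounded}
Let $\Sigma\supset S$ have bounded size.
\begin{itemize}
\item[1.] The groups $H^1(G_{K_1,\Sigma},\mu_\ell)$ and $H^i_\Sigma(E[\lambda])$ have bounded order, and $\#H^1_\Sigma(W)\leq N^{O(1)}$.
\item[2.] There is a bounded $b\geq1$ such that $\ell^b$ kills $E(K_v)[\ell^\infty]$ for all $v\in S$, and $\psi(G_K)\supset1+\ell^b\CO$.
\end{itemize}
\end{lemma}

\begin{proof}
The field $K_1$ has bounded degree and contains $\mu_\ell$. Kummer theory bounds the first group in terms of the rank of the $\Sigma$-units and the $\ell$-rank of the class group. Inflation-restriction then bounds $H^1_\Sigma(E[\lambda])$, and \eqref{euler} bounds $H^2_\Sigma(E[\lambda])$. The module $W$ is a successive extension of $2m$ copies of $E[\lambda]$. This gives 1.

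The curve has potentially good reduction everywhere, so its component groups have order at most $4$. If $v\in S$ and $v\nmid6\ell$, the reduction is additive and the $\ell$-power torsion injects into the component group. If $v\mid6\ell$, there are finitely many possibilities for $K_v$, so the residue field and the torsion of the formal group are bounded too. Finally, $\psi(G_K)\CO_K^\times=\CO^\times$ by the theory of complex multiplication. So $\psi(G_K)$ contains all twelfth powers.
\end{proof}

We use the following deterministic polynomial time algorithms, in which the degree of the number field may vary.
\begin{itemize}
\item Linear algebra over $\BZ$, lattice reduction, and factorization of polynomials over number fields \cite{LLL,Len}. These give automorphisms, fixed fields and roots. They also give a presentation of any field of polynomial degree generated by polynomially many numbers of polynomial logarithmic height.
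\item The computation of all multiplicative relations among given elements of a number field \cite{Ge}.
\item The computation of the ring of integers, given a list of primes containing the ramified ones \cite[Theorems 1.2 and 1.4]{BL}.
\end{itemize}
We also use Berlekamp's algorithm, which factors polynomials over a finite field in time polynomial in the input length and the characteristic.

Let $M$ be a multiple of $N$ with a bounded number of prime factors. Let $F_M$ be the maximal $\ell$-extension of $K_1$ in $K(E[M])$. It is abelian over $K$ and contains $K_m$. In the rest of this section, $F=F_M$, $\CG=\Gal(F/K)$, $U=\CO_F^\times$, and $\Sigma$ consists of $S$ and the primes dividing $M$. The group $\CG$ is a subquotient of $(\CO_K/M)^\times$, so it has a bounded number of generators.

\begin{prop}\label{units}
Generators of a subgroup of $U$ of finite index prime to $\ell$ can be computed in time $(HM)^{O(1)}$.
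\end{prop}

\begin{proof}
We first construct a subgroup of finite index. The conductor of $F/K$ divides $M'=M\cdot\Norm(\Delta)$. Let $F'=K(E[M'])$, let $t=6M'+1$, and let $\Psi_t$ be the $t$-th division polynomial. If $T\in E[M']$ has annihilator $\ff\neq(1)$, then $\Delta^{t^2-1}\Psi_t(T)^{-12}$ is the usual elliptic function $\Theta$ attached to the ideal $(t)$, evaluated at $T$. We need the following facts \cite[II.2.4 and II.5.1]{dS}. The number $\Theta(T)$ lies in the ray class field modulo $\ff$, and its conjugates over $K$ differ by units. For a character $\theta$ of conductor $\ff$, the sum $\sum_\sigma\theta(\sigma)\log|\Theta(T)^\sigma|$ is a nonzero multiple of $L'(0,\theta)$, hence is nonzero.

Let $V_0$ be generated by the roots of unity of $F$ and the units
\[\Norm_{F'/F}(\Psi_t(T))^{\sigma-1},\qquad T\in E[M']\setminus\{O\},\quad\sigma\in\CG .\]
Denote these generators by $u_1,u_2,\dots$. The group $V_0$ is $\CG$-stable. Each nontrivial character of $\CG$ has conductor $\neq(1)$, so it occurs in $V_0\otimes\BC$. By Dirichlet's theorem, $V_0$ has finite index in $U$. The $u_i$ are computed in time $(HM)^{O(1)}$, so their logarithmic heights are $(HM)^{O(1)}$. The regulator of any number field exceeds $1/5$ by \cite{Fri}. Hence $\log[U:V_0]\leq(HM)^{O(1)}$.

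Now suppose that we have a $\CG_1$-stable group $V$ with $V_0\subset V\subset U$, where $\CG_1=\Gal(F/K_1)$. We compute the $\BF_\ell[\CG_1]$-module $\bar V=V/V^\ell$. Let
\[\bar V_1=\ker\big(\bar V\to F^\times/F^{\times\ell}\big).\]
As $V$ contains the roots of unity, $\bar V_1=0$ if and only if $\ell\nmid[U:V]$. Since $\CG_1$ is an $\ell$-group, $\bar V_1\neq0$ implies $\bar V_1^{\CG_1}\neq0$. The quotient $\bar V^{\CG_1}/\bar V_1^{\CG_1}$ embeds in $H^1(G_{F,\Sigma},\mu_\ell)^{\CG_1}$. So its dimension is at most
\[\dim H^1(G_{K_1,\Sigma},\mu_\ell)+\dim H^2(\CG_1,\mu_\ell)\leq c_0,\]
with $c_0$ bounded. Take any subspace of $\bar V^{\CG_1}$ of dimension $\min(c_0+1,\dim\bar V^{\CG_1})$, and test each of its boundedly many nonzero elements for being an $\ell$-th power in $F$. If none is, then $\bar V_1=0$ and we stop. Otherwise we adjoin an $\ell$-th root $y$ to $V$. The new group is again $\CG_1$-stable, and its index in $U$ is $\ell$ times smaller.

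There are $(HM)^{O(1)}$ steps. To keep the numbers small, we store with each $y$ an expression $y=\prod u_i^{r_i}$ in $U\otimes\BQ$, and divide $y$ by $\prod u_i^{\lfloor r_i\rfloor}$. Then the height of every generator is at most the sum of the heights of the $u_i$. The elements tested are products of generators with exponents less than $\ell$. So every step takes time $(HM)^{O(1)}$.
\end{proof}

Let $X$ be a finite $G_K$-module killed by $N$, on which $G_F$ acts trivially. Since $\mu_N\subset F$, we have
\[H^1(F,X)=F^\times\otimes\Hom(\mu_N,X).\]
We call a class in $H^1(K,X)$ a \emph{unit class over $F$} if its restriction to $F$ comes from $\CO_F^\times\otimes\Hom(\mu_N,X)$. The definition makes sense for every finite extension of $K$ which contains $\mu_N$ and trivializes $X$. Unit classes form a group. They are preserved by enlarging the field and by maps of $G_K$-modules. If $X\to X'$ is a map of such modules which is a split injection of abelian groups, then a class whose image is a unit class is itself a unit class.

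The next theorem is proved in Section \ref{C}. The Kummer classes of the points of $E(K)$ lie in $H^1_S(W)$, so it implies Theorem \ref{radical}.

\begin{theorem}\label{capitulation}
There are bounded integers $\nu,c$ with the following property. For every $N=\ell^m$ there is a multiple $M\leq(HN)^c$ of $N$, with at most $c$ prime factors, such that $\ell^\nu H^1_S(W)$ consists of unit classes over $F_M$.
\end{theorem}

The field generated by the $N$-th roots of all the units is too large to compute with, but only a small part of it is needed.

\begin{prop}\label{field}
In time $(HM)^{O(1)}$ one can compute a Galois extension $L/K$ containing $F$, together with $\CO_L$, such that $L/K$ is unramified outside $\Sigma$ and every unit class over $F$ in $H^1(K,W)$ restricts to zero over $L$.
\end{prop}

\begin{proof}
Proposition \ref{units} gives the $\CG$-module $U/U^N$. The module $Y=\Hom(\mu_N,W)$ is free of rank two over $\BZ/N$. We compute $\mathcal X=(U/U^N\otimes Y)^{\CG}$. Since $U/U^N$ injects into $F^\times/F^{\times N}$, the group $\mathcal X$ embeds in $H^1(G_{F,\Sigma},W)^\CG$, and it contains the restrictions of the unit classes. By inflation-restriction,
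\[\#\mathcal X\leq\#H^1_\Sigma(W)\cdot\#H^2(\CG,W)\leq N^{O(1)}.\]
The images of $\mathcal X$ under all linear forms $Y\to\BZ/N$ generate a $\CG$-stable subgroup of $U/U^N$ of order at most $(\#\mathcal X)^2$. Let $L$ be the corresponding Kummer extension of $F$. It has degree $N^{O(1)}$ over $F$ and has the required properties.
\end{proof}

\section{Recovering the rational points}\label{P}

The main step of this section is the following proposition. Its proof makes no use of complex multiplication.

\begin{prop}\label{lattice}
Let $L/K$ be a finite Galois extension containing $K(W)$, given with $\CO_L$, and let $\xi:\Gal(L/K)\to W$ be a cocycle. Suppose $N^2\geq h$. Then one can find all $Q\in E(L)$ such that
\begin{equation}\label{twist}
\sigma Q-Q=\xi(\sigma)\qquad\text{for all }\sigma\in\Gal(L/K),
\end{equation}
and such that $NQ$ is nonzero and of height at most $h$, in time polynomial in $H$, $N$ and the length of the data.
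\end{prop}

We put $D=N^2$ and fix an embedding $L\subset\BC$. Let $Q$ be a point as in the proposition, let $P=NQ$, and write $x(P)=u/w$ with $|u|,|w|\leq2^h$. We will compute a list of nonzero rational functions on $E$, one of which vanishes at $Q$.

\subsection{The lattice of a cocycle}
The group $\Gal(L/K)$ acts on the set $W$ by $\sigma*T=\sigma T+\xi(\sigma)$. Define
\[\CB=\{\beta:W\to\CO_L\mid\sigma\beta(T)=\beta(\sigma*T)\text{ for all }\sigma,T\}\subset\BC^D,\]
and for $\beta\in\CB$ put
\[\Phi_\beta(Z)=\sum_{T\in W}\beta(T)\,x(Z+T).\]
The function $x(Z+T)$ has its only pole at $-T$. So $\Phi_\beta\neq0$ whenever $\beta\neq0$.

By \eqref{twist}, $\sigma(Q+T)=Q+\sigma*T$. Therefore $\CB$ is the product of the rings of integers of the fields $K(Q+T)$, one for each orbit, under the Minkowski embedding. In particular it is a lattice of rank $2D$. These fields have degree at most $2D$ over $\BQ$ and are unramified outside $\ell\cdot\Norm(\Delta)$. For a field of degree $n$ unramified outside a set of primes $\Pi$, the logarithm of the root discriminant is at most $\sum_{q\in\Pi}\log q+\#\Pi\log n$, see \cite[\S1]{Ser}. It follows that
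\begin{equation}\label{covol}
\mathrm{covol}(\CB)^{1/2D}\leq H^{O(D)}.
\end{equation}

We also see that $\Phi_\beta(Q)\in K$. The multiplication formula gives a polynomial in $\CO_K[X]$ of degree $D$, with leading coefficient $w$, whose roots are the $x(Q+T)$. So $w\,x(Q+T)$ is integral. The Weil height of $x$ and the corresponding canonical height differ by $O(\log H)$, see \cite{Sil90}. Hence $x(Q+T)$ has logarithmic Weil height $O(h/D+\log H)=O(\log H)$. As its degree is at most $2D$, its absolute value is $H^{O(D)}$. Since $|w|\leq2^D$, we get
\begin{equation}\label{size}
w\Phi_\beta(Q)\in\CO_K,\qquad|w\Phi_\beta(Q)|\leq H^{O(D)}\|\beta\|.
\end{equation}

\subsection{The auxiliary function}
Let $q\geq H^{c_1}$ be a prime which splits in $K$, where $c_1$ is a large constant. Assume that $q$ is prime to $N\Delta w$ and to the discriminant of $L$. Fix primes $\fP\mid\fp\mid q$ of $L$ and $K$, and let $\tau$ be the Frobenius of $\fP$. Then $K_\fp=\BQ_q$, and the reduction $\bar P\in E(\BF_q)$ is nonzero.

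Suppose for the moment that we know the reduction $\bar Q$ of $Q$ modulo $\fP$. Lift $\bar P=N\bar Q$ to any point $P_0\in E(\BQ_q)$. By Hensel's lemma there is a unique lift $Q_0\in E(L_\fP)$ of $\bar Q$ with $NQ_0=P_0$. The $N$-torsion points $\tau Q_0-Q_0$ and $\xi(\tau)$ have the same reduction, so they are equal. Thus $Q-Q_0$ is a $\BQ_q$-point of the formal group. Write $Q=Q_0+Z(t_0)$ with $t_0\in q\BZ_q$, where $Z(t)$ is the point with formal parameter $t$.

None of the points $\bar Q+\bar T$ is zero. So $x(Q_0+T+Z(t))$ is a power series in $t$ with $\fP$-integral coefficients, and
\[\Phi_\beta(Q_0+Z(t))=\sum_{j\geq0}c_j(\beta)t^j.\]
This series is fixed by $\tau$, so $c_j$ is a homomorphism $\CB\to\BZ_q$. We compute $c_0,\dots,c_{D-1}$ modulo $q^D$. The conditions
\[c_j(\beta)\equiv0\bmod q^{D-j},\qquad0\leq j<D,\]
define a sublattice of $\CB$ of index at most $q^{D(D+1)/2}$. We apply the LLL algorithm to it, using a rational approximation of the Euclidean norm. By \eqref{covol}, this gives a nonzero $\beta$ in the sublattice with
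\[\|\beta\|\leq H^{O(D)}q^{(D+1)/4}.\]
Since $t_0\in q\BZ_q$, we have $w\Phi_\beta(Q)\in\fp^D$. A nonzero element of $\fp^D$ has absolute value at least $q^{D/2}$. On the other hand $D\geq4$, so \eqref{size} gives
\[|w\Phi_\beta(Q)|\leq H^{O(D)}q^{5D/16}<q^{D/2}\]
if $c_1$ is large enough. Hence $\Phi_\beta(Q)=0$.

We know neither $w$ nor $\bar Q$, but there are few cases to try. Only polynomially many primes $q$ are excluded, so we try that many split primes above $H^{c_1}$, and one more. For each $q$ we try all the $O(qD)$ points $\bar Q\in E(\CO_L/\fP)$ such that $N\bar Q\in E(\BF_q)\setminus\{O\}$ and $\tau\bar Q-\bar Q$ is the reduction of $\xi(\tau)$. They are found by Berlekamp's algorithm. In each case we compute $\beta$, and then the zeros of $\Phi_\beta$ in $E(L)$ by factoring a polynomial of degree $O(D)$ over $L$. We keep the zeros which satisfy the conditions of the proposition. This proves Proposition \ref{lattice}.

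\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\nu,c$ be as in Theorem \ref{capitulation}. If $P$ has height at most $h$, then $\ell^\nu P$ has height at most $h'$, for an integer $h'=O(h+\log H)$. Let $N>1$ be the least power of $\ell$ with $N^2\geq h'$.

For each multiple $M\leq(HN)^c$ of $N$ with at most $c$ prime factors, compute the field $L$ of Proposition \ref{field}. List the cocycles $\Gal(L/K)\to W$ by linear algebra. There are $N^{O(1)}$ of them by Lemma \ref{bounded}. Apply Proposition \ref{lattice} to each one with the bound $h'$, and record the points $NQ$. Record $O$ as well.

For the integer $M$ of Theorem \ref{capitulation}, the Kummer class of $\ell^\nu P$ vanishes over $L$. So $\ell^\nu P=NQ$ with $Q\in E(L)$, and $\ell^\nu P$ has been recorded. It remains to divide the recorded points by $\ell^\nu$ in $E(K)$, by factoring polynomials of bounded degree, and to discard the points of height greater than $h$. The total time is $(Hh)^{O(1)}$.
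\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
The curve $X^3+Y^3=nZ^3$ is isomorphic to $E:y^2=x^3-432n^2$ by
\[x=\frac{12nZ}{X+Y},\qquad y=\frac{36n(X-Y)}{X+Y}.\]
Here $K=\BQ(\sqrt{-3})$, $\ell=3$ and $K(E[3])=K(\sqrt[3]{n})$. This extension of $K$ is trivial or cyclic cubic, and it is unramified outside $S$. By Chevalley's formula, the Galois invariants of its $3$-class group have order at most $3^{\#S}$. The coinvariants have the same order. By Nakayama's lemma, the $3$-rank of the class group is at most $3\,\#S$. Thus $s(E)\leq4\,\#S$, and $S$ consists of primes dividing $6n$. Now apply Theorem \ref{main} with the bound $h+\lceil\log_2 12n\rceil$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bsd}]
The rank $r$ of $E(\BQ)$ is bounded by Lemma \ref{bounded}. Over a field of degree at most $6$, the curve $E$ becomes isomorphic to one of nine fixed curves. By Northcott's theorem, the canonical heights of the non-torsion points of $E(\BQ)$ have a positive absolute lower bound. Minkowski's second theorem then shows that $E(\BQ)$ is generated by points of canonical height $O(R)$. Theorem \ref{main} finds all of them.

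The BSD formula bounds the regulator by $(\#E(\BQ)_{\mathrm{tor}})^2|L^{(r)}(E,1)|/\Omega_E$. The conductor is at most $H^{O(1)}$ and $\Omega_E\geq H^{-O(1)}$. So the convexity bound allows us to take $R=H^{O(1)}$.
\end{proof}

\section{The Galois cohomology computation}\label{C}

In this section we prove Theorem \ref{capitulation}. For the cube sum curves $E[\lambda]$ is the trivial module, so the usual hypotheses in the theory of Kolyvagin systems fail. We therefore work up to bounded errors. The auxiliary primes will be selected by their effect on $H^1_S(W_k)$, for a level $k$ which is bounded independently of $m$.

For $\Sigma\supset S$, let $\Sha^i_\Sigma(W_j)$ be the kernel of $H^i_\Sigma(W_j)\to\bigoplus_{v\in\Sigma}H^i(K_v,W_j)$. By the Weil pairing and Poitou--Tate duality, $\Sha^1_\Sigma(W_j)$ and $\Sha^2_\Sigma(W_j)$ are dual. The duality conjugates the action of $\CO$, which does not change the elementary divisors.

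\subsection{Choice of the level}
Let $T_\ell$ be the Tate module of $E$. By Lemma \ref{bounded},
\[H^2_S(T_\ell)\cong\bigoplus_{i=1}^t\CO/\lambda^{j_i},\qquad1\leq j_i\leq\infty,\]
with $t$ bounded and $\lambda^\infty=0$. We have no control over the $j_i$. Let $C$ be a large integer, to be chosen in terms of $s$. There is an $e\in\{1,2C,\dots,(2C)^t\}$ such that no $j_i$ lies in the interval $(e,2Ce]$. Put
\[k=Ce,\qquad d=\#\{i\mid j_i>2k\}.\]
We call a finite $\CO$-module \emph{small} if its length is $O(e)$, with an implied constant independent of $C$. We take $C$ so large that all the small modules below have length less than $2k$. Then $e$ and $k$ are bounded. If $m\leq k$, Theorem \ref{capitulation} is trivial for $\nu\geq k$. So we assume $m>k$.

\begin{lemma}\label{forms}
There are $\CO$-linear maps $\alpha_0,\dots,\alpha_d:H^1_S(W_k)\to W_k$ whose common kernel is small, and such that any $d$ of them have a small common kernel on $\Sha^1_S(W_k)$.
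\end{lemma}

\begin{proof}
By \eqref{euler}, the rank of $H^1_S(T_\ell)$ exceeds that of $H^2_S(T_\ell)$ by one. Its torsion is $E(K)[\ell^\infty]$, which is bounded. The universal coefficient theorem over $\CO$ gives
\begin{equation}\label{shape}
H^1_S(W_k)\cong\CO_k^{d+1}\oplus(\text{small}),\qquad H^2_S(W_k)\cong\CO_k^{d}\oplus(\text{small}).
\end{equation}
By local duality and Lemma \ref{bounded}, $\Sha^2_S(W_k)$ has bounded index in $H^2_S(W_k)$. So $\Sha^1_S(W_k)$ has length $2kd+O(e)$, and $\lambda^e\Sha^1_S(W_k)$ is generated by $d$ elements. Hence $\CO_k^{d+1}$ has a basis $v_0,\dots,v_d$ in which the projection of $\Sha^1_S(W_k)$ is $\bigoplus\lambda^{t_i}\CO_kv_i$, with $t_0=2k-O(e)$. Let $v_0^*,\dots,v_d^*$ be the dual basis, and identify $\CO_k$ with $W_k$. We take $\alpha_i=v_i^*$ for $i\geq1$, and $\alpha_0=v_0^*+\dots+v_d^*$.
\end{proof}

\subsection{The auxiliary primes}
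We use the following theorem of Weiss \cite{Wei}, in the form \cite[Theorem 1.1]{TZ}. Let $L/K$ be a finite Galois extension, let $K'$ be an intermediate field with $L/K'$ abelian, and let $g\in\Gal(L/K')$. Let $n'$ and $D'$ be the degree and the absolute discriminant of $K'$. Let $\mathcal Q$ be the largest norm of the conductor of a character of $\Gal(L/K')$. Then there is a prime $\fq$ of $K$, unramified in $L$, whose Frobenius is conjugate to $g$ and whose norm is a prime number
\[\Norm(\fq)\ll\big(D'\mathcal Q\,n'^{\,n'}\big)^{694}.\]

\begin{lemma}\label{primes}
There are distinct primes $\fq_0,\dots,\fq_d\notin S$, with prime norms $q_i\leq(HN)^{O(1)}$, which have the following properties.
\begin{itemize}
\item[1.] The prime $\fq_i$ splits completely in $K_{m+2}$. In particular, the ray class field modulo $\fq_i$ has a cyclic subextension $K^{(i)}/K$ of degree $N$, totally ramified at $\fq_i$.
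\item[2.] The prime $\fq_i$ splits completely in $K^{(j)}$ for $j<i$.
\item[3.] The map $v\mapsto v(\mathrm{Frob}_{\fq_i})$ on $H^1_S(W_k)$ is a unit multiple of $\ell^{2b}\alpha_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Evaluation of cocycles gives a homomorphism
\[G_{K^\ab}\to\mathcal H=\Hom_\CO(H^1_S(W_k),W_k).\]
Let $\mathcal J$ be its image. Conjugation shows that $\mathcal J$ is stable under $\psi(G_K)$, so $\ell^b\CO\mathcal J\subset\mathcal J$. The classes killed by $\mathcal J$ come from $H^1(\Gal(K^\ab/K),W_k)$. This group is killed by $\ell^b$, because the abelian group $\Gal(K^\ab/K)$ has an element acting as $1+\ell^b$. By duality $\CO\mathcal J\supset\ell^b\mathcal H$. So there are $g_i\in G_{K^\ab}$ mapping to $\ell^{2b}\alpha_i$.

Let $\Omega$ be the extension of $K_k$ cut out by $H^1_S(W_k)$. It is Galois over $K$, abelian over $K_k$, of bounded degree, and unramified outside $S$. So its discriminant is $H^{O(1)}$. Let $M_0$ be the product of the cubes of the rational primes below $S$. Suppose that the $\fq_j$ with $j<i$ have been chosen, and put
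\[L=\Omega\,K_{m+2}(\mu_{M_0})\,K^{(0)}\cdots K^{(i-1)}.\]
The primes of $S$ and the earlier $\fq_j$ ramify in $L$. The extension $L/K_k$ is abelian, and its conductors have norm at most $(HNq_0\cdots q_{i-1})^{O(1)}$. We apply the theorem above with $K'=K_k$ and $g=g_i$ to obtain $\fq_i$. As $g_i$ is trivial on $K^\ab$, the splitting conditions hold. Since $d$ is bounded, the bound for $q_i$ follows by induction.

Finally, $\mu_{\ell^2N}\subset K_{m+2}$, so $q_i\equiv1\bmod\ell^2N$. The ray class group $(\CO_K/\fq_i)^\times/\CO_K^\times$ is therefore cyclic of order divisible by $N$.
\end{proof}

Choose a generator $\pi_i$ of $\fq_i$. For $j\leq m$, local class field theory gives $H^1(K_{\fq_i},W_j)=\Hom(K_{\fq_i}^\times,W_j)$. We define
\[a_i:H^1(K,W_j)\to W_j,\qquad a_i(v)=v(\pi_i).\]
On classes unramified at $\fq_i$, this is evaluation at Frobenius. For $J\subset\{0,\dots,d\}$, put $S_J=S\cup\{\fq_i\mid i\in J\}$.

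\begin{lemma}\label{core}
Let $\#J\geq d$.
\begin{itemize}
\item[1.] For $j=k$ and $j=m$, the map $H^2_{S_J}(W_j)\to\bigoplus_{i\in J}H^2(K_{\fq_i},W_j)\cong\CO_j^{\#J}$ is surjective with small kernel.
\item[2.] The map $(a_0,\dots,a_d):H^1_{S_J}(W)\to W^{d+1}$ has small cokernel.
\end{itemize}
\end{lemma}

\begin{proof}
We first explain how to pass from level $k$ to level $m$. Let $X_j\subset H^1_{S_J}(W_j)$ be either $\Sha^1_{S_J}(W_j)$ or the common kernel of the $a_i$. Consider the maps induced by $W_k\subset W_m$. By Lemma \ref{bounded} and the long exact sequence, the image of $H^1_{S_J}(W_k)$ has bounded index in $H^1_{S_J}(W_m)[\ell^k]$. The corresponding local maps have bounded kernels at the primes of $S$, and they are injective at the $\fq_i$. These bounds do not depend on $C$. Hence
\[\len X_m[\ell^k]\leq\len X_k+O(1).\]
If $X_k$ is small, then $X_m[\ell^k]$ is small, and so has length less than $2k$. This forces $X_m=X_m[\ell^k]$. Thus $X_m$ is small as well.

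The surjectivity in 1 follows from the Poitou--Tate sequence, as $S$ is not empty. The kernel contains $\Sha^2_{S_J}(W_j)$ with bounded index. A class in $\Sha^1_{S_J}(W_k)$ lies in $\Sha^1_S(W_k)$ and is killed by the $a_i$ with $i\in J$. By Lemmas \ref{forms} and \ref{primes}, this group is small. So $\Sha^1_{S_J}(W_m)$ is small too, and duality gives 1.

For 2 we may assume $\#J=d$. By 1 and \eqref{euler},
\begin{equation}\label{count}
\len H^1_{S_J}(W_j)=2j(d+1)+O(e),\qquad j=k,m.
\end{equation}
Comparing with \eqref{shape}, we see that $H^1_{S_J}(W_k)/H^1_S(W_k)$ is small. By Lemmas \ref{forms} and \ref{primes}, the common kernel of the $a_i$ is small at level $k$, hence also at level $m$. Now \eqref{count} with $j=m$ gives 2.
\end{proof}

\subsection{Derivatives of units}
From now on $C$ is fixed, so small modules have bounded length. Put $M=Nq_0\cdots q_d$. The ray class field modulo $\fq_i$ lies in $K(E[q_i])$, so $F_M$ contains all the $K^{(i)}$. We identify $W$ with $\CO_m$ as an $\CO$-module.

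\begin{prop}\label{derivative}
There is a bounded $\nu_1$ with the following property. Let $\#J\geq d$, and let $v\in H^1_{S_J}(W)$ satisfy $a_i(v)=0$ for all $i\in J$. Then $\ell^{\nu_1}v$ is a unit class over $F_M$.
\end{prop}

\begin{proof}
Put $\Sigma=S_J$. Let $F\subset F_M$ be the compositum of $K_m$ and the $K^{(i)}$ with $i\in J$. We show that $\ell^{\nu_1}v$ is a unit class over $F$. Let $\CG=\Gal(F/K)$ and
\[G=\prod_{i\in J}\Gal(K^{(i)}/K),\qquad R=\CO_m[G].\]
The group $G$ is a quotient of $\CG$, and $R$ is a local ring. Choose isomorphisms $\chi_i:\Gal(K^{(i)}/K)\to\BZ/N$, and put $\sigma_i=\chi_i^{-1}(1)$ and $x_i=\sigma_i-1$. The $x_i$ generate the augmentation ideal $I$ of $R$, and they form a basis of $I/I^2$ over $\CO_m$.

\smallskip
\emph{Step 1. A complex of free modules.}
Let $\varepsilon$ be the cyclotomic character, and let $\sigma\in G_K$ act on $\BZ_\ell[\CG]$ by $\varepsilon(\sigma)[\sigma]^{-1}$. By Shapiro's lemma and Kummer theory, $H^1_\Sigma$ of this module is $\CO_{F,\Sigma}^\times\otimes\BZ_\ell$. By the theory of the Brauer group, its $H^2_\Sigma$ maps onto
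\begin{equation}\label{brauer}
\ker\Big(\bigoplus_{w}\BZ_\ell\xrightarrow{\ \mathrm{sum}\ }\BZ_\ell\Big),
\end{equation}
where $w$ runs over the primes of $F$ above $\Sigma$.

The ring homomorphism $\BZ_\ell[\CG]\to R$ given by $[\sigma]\mapsto\varepsilon(\sigma)\psi(\sigma)^{-1}[\sigma]$ factors through one local factor $\Lambda$ of $\BZ_\ell[\CG]$. It makes $R$ a Galois module on which $\sigma$ acts by $\psi(\sigma)[\sigma]^{-1}$. In particular $R/I=W$. The complex $R\Gamma(G_{K,\Sigma},\Lambda)$ is perfect, and its formation commutes with change of coefficients \cite[Proposition 1.6.5]{FK}. We represent it by a minimal complex of free $\Lambda$-modules
\[P^0\xrightarrow{\ \partial^0\ }P^1\xrightarrow{\ \partial^1\ }P^2 .\]
The rank of $P^i$ is $n_i=\dim H^i_\Sigma(E[\lambda])$. So the $n_i$ are bounded, and $n_1=n_0+n_2+1$ by \eqref{euler}.

\smallskip
\emph{Step 2. Minors give units.}
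Choose bases, and regard $\partial^1$ as a list of $n_2$ linear forms on $P^1$. For any list $\varphi$ of $n_0$ linear forms on $P^1$, define $z_\varphi\in P^1$ by
\begin{equation}\label{minor}
\eta(z_\varphi)=\det(\eta,\varphi,\partial^1)\qquad\text{for all linear forms }\eta .
\end{equation}
Then $\partial^1z_\varphi=0$, so $z_\varphi$ gives an element of $\CO_{F,\Sigma}^\times\otimes\BZ_\ell$. We claim that it lies in $\CO_F^\times\otimes\BZ_\ell$.

The valuation map takes values in the torsion-free module $\bigoplus_w\BZ_\ell$. So it suffices to check that the valuations vanish after applying each character $\theta:\Lambda\to\overline{\BQ}_\ell$. If $\theta$ is nontrivial on all the decomposition groups at $\Sigma$, the $\theta$-part of $\bigoplus_w\BZ_\ell$ is zero. Otherwise the $\theta$-part of \eqref{brauer} is nonzero; for $\theta=1$ this uses $\#\Sigma\geq2$. Then $\theta(\partial^1)$ is not surjective, its rows are dependent, and $\theta(z_\varphi)=0$. This proves the claim.

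The restriction to $F$ of the class of $z_\varphi$ is the family of conjugates of this unit. So its image in $H^1_\Sigma(R)$ is a unit class. Formula \eqref{minor} is multilinear in $\varphi$, and a change of bases multiplies it by a unit. Hence \eqref{minor} defines a unit class in $H^1_\Sigma(R)$ for any bases of the modules $P^i\otimes R$, and for any list $\varphi$ of $R$-linear forms on $P^1\otimes R$.

\smallskip
\emph{Step 3. The linear terms.}
Let $C^\bullet=P^\bullet\otimes_\Lambda R/I$. It computes $H^\bullet_\Sigma(W)$. Let $Z\subset C^1$ be the module of cocycles. By Lemma \ref{core}, the maps
\[C^2\to H^2_\Sigma(W)\to H^2(K_{\fq_i},W)\cong\CO_m,\qquad i\in J,\]
are part of a system of coordinates on $C^2$. Lift this system to $P^2\otimes R$. The rows of $\partial^1$ then consist of forms $f_i$ for $i\in J$, which vanish modulo $I$, and a list $g$ of other forms. Let $\bar g$ be the reduction of $g$ modulo $I$. Then $Z=\ker\bar g$. The cokernel of $\bar g$ is the kernel in part 1 of Lemma \ref{core}, so it has bounded length.

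Write $f_i=\sum_{j\in J}x_jf_{ij}$, and let $\bar f_{ij}$ be the reduction of $f_{ij}$ modulo $I$. The connecting map of
\[0\to I/I^2\to R/I^2\to W\to0\]
is, up to sign, the cup product with $\sum_j\chi_j\otimes x_j$. Hence for $y\in Z$, the element $\bar f_{ij}(y)$ is, up to sign, the localization of $y\cup\chi_j$ at $\fq_i$.

If $j<i$, this vanishes by part 2 of Lemma \ref{primes}. Since the ring $\CO_m$ is self-injective, it follows that
\begin{equation}\label{triangle}
\bar f_{ij}\text{ is a linear combination of the forms }\bar g\quad\text{for }j<i.
\end{equation}
Now let $j=i$. As $\mu_{2N}\subset K_{\fq_i}$, the cup product on $\Hom(K_{\fq_i}^\times,\BZ/N)\cong(\BZ/N)^2$ is perfect and alternating. The local component of $\chi_i$ is surjective on the units, and it kills $\pi_i$ by the reciprocity law. Therefore
\begin{equation}\label{diagonal}
\bar f_{ii}|_Z\text{ is a unit multiple of }a_i .
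\end{equation}

\smallskip
\emph{Step 4. The derivative.}
Let $\CN=\sum_{\sigma\in G}\sigma$, and let $\CD=\prod_{i\in J}\CD_i$ with $\CD_i=\sum_{r=0}^{N-1}r\sigma_i^r$. In $R$ we have $x_i\CD_i=-\sum_r\sigma_i^r$, and so $x_i^2\CD_i=0$. Expand \eqref{minor} by multilinearity in the rows $f_i$. The operator $\CD$ kills every term with a repeated $x_j$, and it sends $\prod_{j\in J}x_j$ to $\pm\CN$. The surviving terms are indexed by the permutations of $J$. Any permutation other than the identity sends some $i$ to some $j<i$, and its term vanishes by \eqref{triangle}. So $\CD z_\varphi=\pm\CN\kappa$, where $\kappa\in Z$ is given by
\begin{equation}\label{kappa}
\eta(\kappa)=\det\big(\eta,\bar\varphi,(\bar f_{ii})_{i\in J},\bar g\big).
\end{equation}
Multiplication by $\CN$ is a map of Galois modules $W=R/I\to R$, and it is a split injection of abelian groups. By Step 2, the class of $\kappa$ in $H^1_\Sigma(W)$ is a unit class.

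\smallskip
\emph{Step 5. The class of $\kappa$.}
The kernel of $\partial^0:C^0\to C^1$ is $E(K)[N]$, which is killed by $\ell^b$. By self-injectivity, we can choose $\bar\varphi:C^1\to C^0=\CO_m^{n_0}$ with $\bar\varphi\partial^0=\ell^b$. Consider
\[\Xi=\big(\bar\varphi,(\bar f_{ii})_{i\in J},\bar g\big):\CO_m^{n_1}\to\CO_m^{n_1-1}.\]
The map $\bar g$ has a cokernel of bounded length. So does $(\bar f_{ii})_{i\in J}$ on $\ker\bar g$, by \eqref{diagonal} and part 2 of Lemma \ref{core}. So does $\bar\varphi$ on the coboundaries, which are killed by the other two maps. Hence the cokernel of $\Xi$ has bounded length, say $\delta$. Putting $\Xi$ in Smith normal form, we see from \eqref{kappa} that
\[\lambda^\delta\ker\Xi=\CO_m\kappa .\]
Let $y\in Z$ represent $v$. By \eqref{diagonal} and the hypothesis on $v$, the element $\ell^by-\partial^0\bar\varphi(y)$ lies in $\ker\Xi$. So $\ell^{b+\delta}v$ is a multiple of the class of $\kappa$, and it is a unit class.
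\end{proof}

\subsection{Proof of Theorem \ref{capitulation}}
Let $J_i=\{0,\dots,d\}\setminus\{i\}$. By Lemma \ref{core}, there are a bounded $\nu_2$ and classes $y_i\in H^1_{S_{J_i}}(W)$ such that
\[a_i(y_i)=\ell^{\nu_2},\qquad a_j(y_i)=0\quad(j\neq i).\]
By Proposition \ref{derivative} with $J=J_i$, each $\ell^{\nu_1}y_i$ is a unit class over $F_M$.

Now let $v\in H^1_S(W)$. The class
\[v'=\ell^{\nu_2}v-\sum_{i=0}^da_i(v)y_i\]
is killed by all the $a_i$. By Proposition \ref{derivative} with $J=\{0,\dots,d\}$, the class $\ell^{\nu_1}v'$ is a unit class over $F_M$. Therefore so is $\ell^{\nu_1+\nu_2}v$. By Lemma \ref{primes}, the integer $M=Nq_0\cdots q_d$ is at most $(HN)^{O(1)}$, and it has at most $d+2$ prime factors. This proves Theorem \ref{capitulation}, and with it the results of the introduction.

\end{document}
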